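\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheoremstyle{theoremstyle}{10pt}{5pt}{\itshape}{}{\bfseries}{:}{.5em}{}
\theoremstyle{theoremstyle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\LL}{\mathsf{L}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\AAA}{\mathsf{A}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\Spec}{\mathsf{Spec}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\td}{\mathsf{td}}
\newcommand{\ind}{\mathsf{ind}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\m}{\mathfrak{m}}

\title{{\bf Virtual points in algebraic Morava $K$-theory}}
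\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety in characteristic zero whose cobordism class lies outside the Landweber ideal $(p,v_1,\dots,v_{n-1})$. We show that in every Morava $K$-theory of height less than $n$ there is a class on $X$, defined over the base field, which is numerically a rational point. It follows that the function field of $X$ creates no new numerical classes in these theories, nor in mod $p$ Chow groups of codimension less than $p^{n-1}$. We deduce an index reduction theorem for function fields of arbitrary varieties. Finally we construct, for every $r\geq 3$, a $C_{r+1}$ field of $u$-invariant $2^r+1$.
\end{abstract}

\tableofcontents

\section{Introduction}
The motivic Landweber exact functor theorem of Naumann, Spitzweck and {\O}stv{\ae}r \cite{NSO} places algebraic cobordism over the stack of formal groups. The height filtration of that stack thereby becomes a tool in algebraic geometry. A guiding idea, studied for instance in \cite{SS}, is that a theory of small height should not notice an obstruction to rational points of large height. In this paper we prove a form of this principle for all smooth projective varieties.

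Fix a prime $p$ and a field $k$ of characteristic zero. Let $\LL$ be the Lazard ring and $I_n=(p,v_1,\dots,v_{n-1})\subseteq\LL$ the $n$th Landweber ideal. A smooth projective variety $X$ has \emph{height at least $n$} if it receives a morphism from a smooth projective variety whose class in $\LL$ is not in $I_n$. This holds if the class of $X$ itself is not in $I_n$, which is a condition on Chern numbers. For example, $X$ has height at least two if the genus attached to a supersingular elliptic curve in characteristic $p$ does not vanish on $X$. A smooth hypersurface of degree $d$ in $\PP^N$ has height at least $n$ if $d^n\leq N$. In the next three statements $X$ is geometrically connected.

A variety of large height need not have a zero-cycle of degree prime to $p$. Our main result, Theorem \ref{main}, says that theories of smaller height nevertheless find a point on it. Write $\KK(m)$ for algebraic Morava $K$-theory, $\deg$ for pushforward to the base field, and $\rk$ for restriction to the generic point.

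\begin{theorem*}
Suppose $X$ has height at least $n$ and $1\leq m<n$. There is a class $\pi\in\KK(m)(X)$ such that
\[
\deg(\pi\cdot u)=\rk(u)
\]
for every field extension $E/k$ and every $u\in\KK(m)(X_E)$.
\end{theorem*}

The class of a rational point has this property, so we call $\pi$ a \emph{virtual point}. The bound $m<n$ is sharp. For $n=2$ the theorem provides a virtual vector bundle $\mathcal{E}$ on $X$ with
\[
\chi(X_E,\mathcal{E}\otimes\mathcal{V})\equiv\operatorname{rank}\mathcal{V}\pmod p
\]
for all vector bundles $\mathcal{V}$ on $X_E$.

A virtual point can be used to specialize classes from $k(X)$ to $k$. This gives the following, see Theorem \ref{descent} and Corollary \ref{chow}.

\begin{theorem*}
Suppose $X$ has height at least $n\geq 2$, and let $Y$ be smooth, projective and geometrically connected. Every class in $\KK(m)(Y_{k(X)})$ with $1\leq m<n$, and every class in $\CH^j(Y_{k(X)})/p$ with $j<p^{n-1}$, has the same geometric intersection numbers as a class defined over $k$.
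\end{theorem*}

For geometrically cellular $Y$, this says that the images in the cohomology of the split variety are the same. Taking for $Y$ a Severi--Brauer variety leads to Theorem \ref{index}. Here $\ind_p$ denotes the $p$-part of the index.

\begin{theorem*}
If $X$ has height at least $n\geq 2$ and $A$ is a central simple $k$-algebra, then
\[
\ind_p(A_{k(X)})\geq\min\{\ind_p(A),\,p^{n-1}\}.
\]
\end{theorem*}

Earlier results of this type use special properties of the motive of $X$. For Chow groups and quadrics there is Vishik's Main Tool Lemma \cite{Vgeneric}. It was carried over to varieties with a special correspondence and to norm varieties by Zainoulline \cite{Z} and by Karpenko and Merkurjev \cite{KM}. For those varieties the known statements are finer than ours: they concern cycles up to rational equivalence and torsion, and they may allow larger codimension. The behavior of Morava motives under function fields of norm varieties and quadrics is studied by Sechin and Semenov \cite{SS} and by Lavrenov and Sechin \cite{LS}. Exact index reduction formulas are known for twisted flag varieties \cite{MPW}. For a general $X$, the closest earlier results known to us are the degree formulas of Rost and Levine--Morel \cite{LM}, and Voevodsky's use of $\nu_n$-varieties \cite{Voe}. The theorems above place no condition on the motive of $X$ or on the dimension of $Y$.

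The proof takes place on a valuation ring which connects two strata of the stack of formal groups. The generic fiber has height $m$, so by Lazard's theorem it is isomorphic to a constant formal group. This isomorphism extends to a homomorphism over the valuation ring which vanishes on the special fiber. By Vishik's classification of unstable operations \cite{Vops}, an algebraic counterpart of work of Ravenel and Wilson \cite{RW}, it defines a multiplicative operation. On the generic fiber the operation is invertible and satisfies Riemann--Roch. On the special fiber it is the rank. Comparing the two fibers produces the virtual point.

In the last section we insert these results into the towers of function fields introduced by Merkurjev \cite{Mer}. Vishik \cite{Vu} constructed fields of $u$-invariant $2^r+1$ for $r\geq3$. Such a field cannot be $C_r$, and Theorem \ref{uinv} shows that the next value is attained.

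\begin{theorem*}
For every $r\geq 3$ there is a $C_{r+1}$ field of $u$-invariant $2^r+1$.
\end{theorem*}

We should say where the method stops. It is numerical, it is restricted to characteristic zero, and it does not produce zero-cycles. One would like to know whether every variety of height at least two over a totally imaginary number field has a zero-cycle of degree prime to $p$. By Lemma \ref{forms} this would give the property $C_2^0$ conjectured for such fields by Kato and Kuzumaki \cite{KK}. We do not settle this question.

\section{Preliminaries on formal group laws}
Let $v_i\in\LL$ be the coefficient of $x^{p^i}$ in the $p$-series of the universal formal group law. The ideals $I_n$ are prime and $v_n\notin I_n$. For $m\geq1$ and $q=p^m$, let $H_m$ be the Honda law over $\F_p$. It is the reduction of the law with logarithm $\sum_i x^{q^i}/p^i$, and $[p]_{H_m}(x)=x^q$. Its classifying map $\LL\to\F_p$ kills $I_m$. It also kills all homogeneous elements whose degree is not divisible by $q-1$.

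Over a field of characteristic $p$, the $p$-series of a law of height $m$ is a power series in $x^q$. Over an algebraically closed field, such a law is isomorphic to $H_m$ \cite{Laz}.

\begin{lemma}\label{arc}
Suppose $1\leq m<n$. There is a valuation ring $(V,\m)$ containing $\F_p$, a ring map $\theta\colon\LL\to V$ classifying a law $F$, and a homomorphism $\gamma\colon F\to H_m$ over $V$, such that
\[
\theta^{-1}(\m)=I_n,\qquad \gamma'(0)\neq0,\qquad \gamma\equiv0\pmod{\m}.
\]
\end{lemma}
\begin{proof}
Let $\Lambda$ be an algebraic closure of the fraction field of $\LL/I_m$. Choose a valuation ring $V$ of $\Lambda$ which dominates the localization of $\LL/I_m$ at $I_n/I_m$, and let $\theta$ be the natural map. Then $\theta^{-1}(\m)=I_n$, and $v=\theta(v_m)$ is a nonzero element of $\m$. Thus $F$ has height $m$ over $\Lambda$, and
\[
[p]_F(x)=g(x^q),\qquad g(y)=vy+\cdots\in V[[y]].
\]
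Choose an isomorphism $\gamma(x)=\sum_{j\geq1}b_jx^j$ from $F$ to $H_m$ over $\Lambda$. In particular $b_1\neq0$. The identity $\gamma([p]_F(x))=\gamma(x)^q$ reads
\[
\sum_i b_i\,g(y)^i=\sum_j b_j^q\,y^j.
\]
If $g_{ij}\in V$ is the coefficient of $y^j$ in $g(y)^i$, we get
\[
b_j^q-v^jb_j=\sum_{i<j}g_{ij}b_i .
\]
Assume $b_i\in\m$ for all $i<j$. The equation shows that $b_j$ is integral over $V$, so it lies in $V$. Since $v\in\m$, it then shows that $b_j^q\in\m$. By induction every $b_j$ lies in $\m$.
\end{proof}

\section{Conventions}
Base fields have characteristic zero and smooth schemes are quasi-projective. A field is \emph{$p$-special} if the degrees of its finite extensions are powers of $p$. Every field has a $p$-special algebraic extension which is a union of finite extensions of degree prime to $p$, namely the fixed field of a Sylow subgroup of its absolute Galois group.

We write $\Omega^*$ for the algebraic cobordism of Levine and Morel. On smooth schemes it agrees with $\MGL^{2*,*}$ \cite{Lev}. From \cite{LM} we use the localization sequence, the projective bundle formula, the isomorphisms $\Omega^*(\Spec\,k)\cong\LL$ and $\Omega^*\otimes_\LL\Z\cong\CH^*$, and the generalized degree formula. The latter says that $\Omega^*(Y)$ is generated over $\LL$ by classes $[\widetilde Z\to Y]$, where $Z$ runs over the integral closed subschemes of $Y$ and $\widetilde Z\to Z$ is a resolution of singularities.

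For a formal group law $F$ over a commutative ring $R$ we set
\[
\AAA_{R,F}(Y)=\Omega^*(Y)\otimes_\LL R .
\]
We regard this theory as ungraded. It is the degree zero part of the periodic theory $\Omega^*\otimes_\LL R[t,t^{-1}]$, through which results on graded theories apply to it. Put $\KK(m)=\AAA_{\F_p,H_m}$. The multiplicative law over $\F_p$ gives $K_0/p$ \cite{LM}.

If $Y$ is projective, $\deg\colon\AAA_{R,F}(Y)\to R$ is the pushforward to the base field. If $Y$ is connected, $\rk\colon\AAA_{R,F}(Y)\to R$ is the restriction to the generic point. The map $\rk$ sends $1$ to $1$ and kills the image of $\Omega^j(Y)$ for $j>0$. These elements generate over $R$, so $\rk$ commutes with all pullbacks between connected smooth schemes. We often use the same letter for a class and for its image under a field extension.

\section{The height of a variety}
\begin{definition}
Let $n\geq1$. A smooth projective variety $X$ has height at least $n$ if there is a class $z\in\Omega^*(X)$ with $\deg(z)\notin I_n$.
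\end{definition}

This agrees with the definition in the introduction, and the property is preserved by field extensions. Pushforward along a finite field extension multiplies $\LL$ by the degree of the extension. Hence over a $p$-special field, a connected variety of height at least one is geometrically connected.

\begin{lemma}\label{forms}
Let $Z\subseteq\PP^N$ be the zero scheme of forms of positive degrees $d_1,\dots,d_r$, and let $e_i$ be the largest power of $p$ dividing $d_i$. If $\sum_ie_i^n\leq N$, there is a morphism $W\to Z$ from a connected smooth projective variety of height at least $n$.
\end{lemma}
\begin{proof}
The top Chern class $c$ of $\bigoplus_i\mathcal{O}(d_i)$ vanishes on $\PP^N\smallsetminus Z$. By localization it is an integral combination of classes $[W\to\PP^N]$, where $W$ is connected, smooth and projective and maps to $Z$.

In $\KK(n)(\PP^N)=\F_p[h]/(h^{N+1})$, the class $c=\prod_i[d_i]_{H_n}(h)$ is a unit times $h^s$, where $s=\sum_ie_i^n\leq N$. So $bc=h^N$ for some $b$, and $\deg(bc)=1$. By the projection formula, $\deg(b|_W)\neq0$ for one of the $W$. Any lift of $b|_W$ to $\Omega^*(W)$ has degree outside $I_n$.
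\end{proof}

If $Z$ is smooth, it follows that $Z$ has height at least $n$.

\section{Multiplicative operations}
Vishik \cite[\S6]{Vops} proves that multiplicative operations from $\Omega^*$ to an oriented theory $B$ with localization correspond bijectively to morphisms of formal group laws. Such a morphism consists of a ring map $\varphi$ from $\LL$ to the coefficients of $B$ and a homomorphism $\gamma$ from the law of $B$ to the law classified by $\varphi$. The operation is $\varphi$ on coefficients and sends $c_1(\mathcal{L})$ to $\gamma(c_1(\mathcal{L}))$. The operation need not preserve degrees, and $\gamma'(0)$ need not be invertible.

\begin{proposition}\label{ops}
Let $\gamma\colon F\to G$ be a homomorphism of formal group laws over $R$. There is a unique natural map of $R$-algebras
\[
\gamma^\sharp\colon\AAA_{R,G}(-)\longrightarrow\AAA_{R,F}(-)
\]
with $\gamma^\sharp c_1(\mathcal{L})=\gamma(c_1(\mathcal{L}))$ for all line bundles $\mathcal{L}$. It has the following properties.
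\begin{itemize}
\item[(i)] It commutes with ring maps $R\to R'$ and with extensions of the base field. Moreover $(\delta\circ\gamma)^\sharp=\gamma^\sharp\circ\delta^\sharp$.
\item[(ii)] On a connected variety, $0^\sharp(u)=\rk(u)\cdot1$ and $\rk(\gamma^\sharp u)=\rk(u)$.
\item[(iii)] Suppose $\gamma$ is an isomorphism. Then so is $\gamma^\sharp$, and for smooth projective $X$,
\[
\deg(u)=\deg\bigl(\gamma^\sharp(u)\cdot\td_\gamma(X)\bigr).
\]
Here $\td_\gamma(X)$ is the unit $\prod_i x_i/\gamma(x_i)$, where the $x_i$ are the Chern roots of $T_X$ in $\AAA_{R,F}$.
\end{itemize}
\end{proposition}
\begin{proof}
Apply Vishik's theorem with $\varphi$ the classifying map of $G$, and extend $R$-linearly. This gives existence and uniqueness. Part $(i)$ follows from the uniqueness in that theorem; for a field extension $E/k$ one applies it to the theory $Y\mapsto\AAA_{R,F}(Y_E)$.

The map $u\mapsto\rk(u)\cdot1$, taken on each component, is a natural map of $R$-algebras which kills first Chern classes. It is therefore $0^\sharp$. The second claim in $(ii)$ follows from $0^\sharp\circ\gamma^\sharp=0^\sharp$.

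In $(iii)$ the inverse is $(\gamma^{-1})^\sharp$. The formula is the Riemann--Roch theorem of Panin and Smirnov \cite{Pan}.
\end{proof}

\section{Virtual points}
Throughout this section $X$ is smooth, projective and geometrically connected over $k$.

\begin{definition}
Let $G$ be a formal group law over a field $\kappa$. A virtual point of $X$ for $(\kappa,G)$ is a class $\pi\in\AAA_{\kappa,G}(X)$ such that $\deg(\pi u)=\rk(u)$ for every extension $E/k$ and every $u\in\AAA_{\kappa,G}(X_E)$.
\end{definition}

\begin{lemma}\label{invariance}
The existence of a virtual point is unaffected by extending $\kappa$, or by replacing $G$ with an isomorphic law.
\end{lemma}
\begin{proof}
Let $\kappa\subseteq\kappa'$. A virtual point for $\kappa$ is one for $\kappa'$ by linearity. Conversely, let $\pi'\in\AAA_{\kappa,G}(X)\otimes_\kappa\kappa'$ be a virtual point, and let $\lambda\colon\kappa'\to\kappa$ be $\kappa$-linear with $\lambda(1)=1$. Then $(1\otimes\lambda)(\pi')$ is a virtual point for $\kappa$.

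If $\gamma\colon F\to G$ is an isomorphism and $\pi$ is a virtual point for $G$, then $\gamma^\sharp(\pi)\td_\gamma(X)$ is one for $F$ by Proposition \ref{ops}.
\end{proof}

\begin{theorem}\label{main}
Suppose $X$ has height at least $n$. Let $G$ be a formal group law of height $m<n$ over a field $\kappa$ of characteristic $p$. Then $X$ has a virtual point for $(\kappa,G)$.
\end{theorem}
\begin{proof}
By Lemma \ref{invariance} and Lazard's theorem we may assume $(\kappa,G)=(\F_p,H_m)$. Take $V$, $\m$, $\theta$, $F$ and $\gamma$ as in Lemma \ref{arc}, and let $\Lambda$ be the fraction field of $V$. Choose $z\in\Omega^*(X)$ with $\deg(z)\notin I_n$. Then $a=\theta(\deg z)$ is a unit of $V$.

Over $\Lambda$ the homomorphism $\gamma$ is an isomorphism. By Proposition \ref{ops}$(iii)$ there is a class $\zeta\in\KK(m)(X)\otimes_{\F_p}\Lambda$ with
\[
\gamma^\sharp(\zeta)\cdot\td_\gamma(X)=a^{-1}z\quad\text{in }\AAA_{\Lambda,F}(X).
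\]
Let $E/k$ be an extension and $u\in\KK(m)(X_E)$. Riemann--Roch over $E$ gives
\begin{equation}\label{rr}
\deg(\zeta u)=a^{-1}\deg\bigl(z\cdot\gamma^\sharp(u)\bigr).
\end{equation}
Since $\gamma$ is defined over $V$, the right side of (\ref{rr}) can be computed in $\AAA_{V,F}(X_E)$. Hence it lies in $V$. Modulo $\m$ the operation $\gamma^\sharp$ becomes $0^\sharp$, so by Proposition \ref{ops}$(ii)$ the right side reduces to $a^{-1}\cdot a\cdot\rk(u)$. Thus
\begin{equation}\label{congruence}
\deg(\zeta u)\in\rk(u)+\m,\qquad\text{where }\rk(u)\in\F_p .
\end{equation}

As $1\notin\m$, there is an $\F_p$-linear map $\lambda\colon\Lambda\to\F_p$ with $\lambda(1)=1$ and $\lambda(\m)=0$. Set $\pi=(1\otimes\lambda)(\zeta)\in\KK(m)(X)$. This class does not depend on $E$ or $u$, and (\ref{congruence}) gives
\[
\deg(\pi u)=\lambda(\deg(\zeta u))=\rk(u).\qedhere
\]
\end{proof}

The multiplicative law has height one, so we obtain:

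\begin{corollary}
If $X$ has height at least two, there is $\mathcal{E}\in K_0(X)$ such that $\chi(X_E,\mathcal{E}\otimes\mathcal{V})\equiv\operatorname{rank}\mathcal{V}\pmod p$ for every extension $E/k$ and every vector bundle $\mathcal{V}$ on $X_E$.
\end{corollary}

\begin{remark}
Theorem \ref{main} fails for $m=n$. Let $q=p^n$, and let $X\subseteq\PP^q$ be given by $\sum_it_ix_i^p=0$ over $\C((t_0))\cdots((t_q))$. It has height at least $n$ by Lemma \ref{forms}. Over an extension of degree prime to $p$ the nonzero terms of the equation have distinct valuations. So all closed points of $X$ have degree divisible by $p$.

The theory $\KK(n)$ is graded modulo $q-1=\dim X$, and the degree zero component of a virtual point is again a virtual point. Such a component has the form $b[X]+\xi$ with $b\in\F_p$ and $\xi$ a zero-cycle. Pairing it with a geometric point gives $b=0$. Pairing it with $1$ then gives $\deg\xi\equiv1$, a contradiction.
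\end{remark}

\section{Rationality and base change}
In this section $Y$ denotes a smooth, projective, geometrically connected $k$-variety. Let $E/k$ be a regular extension, so that $E\otimes_k\bar k$ is a field. For a theory $\AAA=\AAA_{\kappa,G}$, a class $y\in\AAA(Y_E)$ defines a linear form
\[
\AAA(Y_{\bar k})\longrightarrow\kappa,\qquad w\longmapsto\deg(yw),
\]
the product being taken over $E\otimes_k\bar k$. We call $y$ \emph{numerically $k$-rational} if some class in $\AAA(Y)$ defines the same form.

\begin{definition}
A regular extension $E/k$ is $n$-neutral if every class in $\KK(m)(Y_E)$ is numerically $k$-rational, for all $Y$ and all $1\leq m<n$.
\end{definition}

\begin{theorem}\label{descent}
If $X$ is geometrically connected of height at least $n$, then $k(X)/k$ is $n$-neutral.
\end{theorem}
\begin{proof}
Let $\pi\in\KK(m)(X)$ be a virtual point. By localization, a class $y\in\KK(m)(Y_{k(X)})$ is the restriction of some $u\in\KK(m)(X\times Y)$. Let $f$ and $g$ be the projections to $X$ and $Y$, and put $y'=g_*(u\cdot f^*\pi)\in\KK(m)(Y)$. For $w\in\KK(m)(Y_{\bar k})$ we have
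\[
\deg(y'w)=\deg\bigl(\pi\cdot f_*(u\cdot g^*w)\bigr)=\rk f_*(u\cdot g^*w)=\deg(yw).
\]
The first equality is the projection formula. The last is base change to the generic point of $X_{\bar k}$.
\end{proof}

The same proof applies to every pair $(\kappa,G)$ as in Theorem \ref{main}.

\begin{corollary}\label{chow}
Suppose $n\geq2$ and $E/k$ is $n$-neutral. For $j<p^{n-1}$, every class in $\CH^j(Y_E)/p$ is numerically $k$-rational.
\end{corollary}
\begin{proof}
Put $m=n-1$ and $q=p^m$. We may assume $1\leq j\leq q-1$. Lift the given class to $y\in\Omega^j(Y_E)$. Its image in $\KK(m)(Y_E)$ defines the same linear form as some class
\[
y'=\sum_Za_Z[\widetilde Z\to Y]\in\KK(m)(Y),\qquad a_Z\in\F_p .
\]
Pairing with a geometric point shows that $a_Y=0$, since $j\geq1$.

Let $W\subseteq Y_{\bar k}$ be a subvariety of dimension $j$ and $w=[\widetilde W\to Y_{\bar k}]$. The element $\deg([\widetilde Z]w)\in\LL$ is homogeneous of dimension $j-\operatorname{codim}Z$. Its image in $\F_p$ is zero unless this number is a nonnegative multiple of $q-1$. For $Z\neq Y$ the number is less than $q-1$, so only the $Z$ of codimension $j$ contribute. For these, $\deg([\widetilde Z]w)$ is the intersection number $Z\cdot W$. Likewise $\deg(yw)$ is the intersection number of the given class with $W$. So the cycle $\sum_{\operatorname{codim}Z=j}a_Z[Z]$ defines the required form.
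\end{proof}

\begin{corollary}\label{cellular}
Suppose $n\geq2$, $E/k$ is $n$-neutral and $Y_{\bar k}$ is cellular. For $1\leq m<n$, the groups $\KK(m)(Y)$ and $\KK(m)(Y_E)$ have the same image in $\KK(m)(Y_{\bar k})$. The same holds for $\CH^j/p$ with $j<p^{n-1}$.
\end{corollary}
\begin{proof}
The cohomology of a smooth projective cellular variety does not change under field extensions, and its intersection pairing is perfect.
\end{proof}

\section{Index reduction}
\begin{theorem}\label{index}
Suppose $n\geq2$ and $E/k$ is $n$-neutral. For every central simple $k$-algebra $A$,
\[
\ind_p(A_E)\geq\min\{\ind_p(A),\,p^{n-1}\}.
\]
In particular this holds for $E=k(X)$, where $X$ is geometrically connected of height at least $n$.
\end{theorem}
\begin{proof}
We may assume that $A$ is a division algebra of degree $p^e$. Let $Y$ be its Severi--Brauer variety. By Karpenko \cite[Proposition 2.1.1]{Kar}, the map $\CH^j(Y)/p\to\CH^j(Y_{\bar k})/p$ is zero for all $j>0$.

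Suppose that $A_E$ has index $p^f$ with $f<e$ and $f<n-1$. Then $A_E$ has a right ideal of reduced dimension $p^e-p^f>0$. It defines a subvariety of $Y_E$ which is geometrically a linear subspace of codimension $p^f$. Since $0<p^f<p^{n-1}$, Corollary \ref{cellular} shows that the class of this subspace modulo $p$ comes from $Y$. This contradicts Karpenko's result.
\end{proof}

\begin{remark}
For $n=2$ and every $p$, the bounds in Theorem \ref{index} and Corollary \ref{chow} are sharp. We use the classical equations for a common subfield. Let $k$ be $p$-special, and let $A_1,A_2$ have degree $p$ with $A_1\otimes A_2$ a division algebra. Consider pairs $(x,y)\in A_1\times A_2$ of elements of reduced trace zero which have the same reduced characteristic polynomial. They are cut out in $\PP^{2p^2-3}$ by forms of degrees $2,\dots,p$. Since $(p-2)+p^2\leq2p^2-3$, Lemma \ref{forms} gives a variety $W$ of height at least two and a nonzero such pair over $k(W)$. The element $x\otimes1-1\otimes y$ is nonzero and not invertible. So the index drops from $p^2$ to $p$ over $k(W)$, and a linear subspace of codimension $p$ becomes rational.
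\end{remark}

\section{Fields of finite diophantine dimension}
A field is $C_n$ if every form of degree $d\geq1$ in more than $d^n$ variables over it has a nontrivial zero.

\begin{lemma}\label{tower}
Let $k$ be $p$-special and $n\geq2$. There is an $n$-neutral extension $k'/k$ such that $k'$ is $p$-special and every $k$-variety of height at least $n$ has a $k'$-point.
\end{lemma}
\begin{proof}
It is immediate from the definition that $n$-neutral extensions are closed under composition and under unions of chains. Well-order the isomorphism classes of connected $k$-varieties of height at least $n$. They are geometrically connected, so we may adjoin their function fields one after the other. By Theorem \ref{descent} the resulting extension $E/k$ is $n$-neutral.

Let $E'/E$ be finite of degree $d$ prime to $p$. Any finite extension of $k$ inside $E'$ is linearly disjoint from $E$, so its degree divides $d$. It is therefore trivial, and $E'/k$ is regular. For $y\in\KK(m)(Y_{E'})$, the pushforward of $y$ to $Y_E$ defines $d$ times the linear form of $y$. So $E'/k$ is $n$-neutral as well. Take for $k'$ the fixed field of a Sylow $p$-subgroup of the absolute Galois group of $E$.
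\end{proof}

\begin{theorem}\label{closure}
For $n\geq2$, every $p$-special field $k$ has an $n$-neutral extension $K$ which is $p$-special and $C_n$. In particular, every central division $k$-algebra of degree at most $p^{n-1}$ remains a division algebra over $K$.
\end{theorem}
\begin{proof}
Put $k_0=k$ and $k_{i+1}=k_i'$ as in Lemma \ref{tower}. The union $K$ is $p$-special and $n$-neutral over $k$. A form of degree $d$ in more than $d^n$ variables over $K$ is defined over some $k_i$. By Lemma \ref{forms} it has a nontrivial zero over $k_{i+1}$. The last assertion follows from Theorem \ref{index}.
\end{proof}

Now let $p=2$ and $r\geq3$. Let $\phi$ be the generic quadratic form of dimension $2^r+1$ over $k=\Q(a_0,\dots,a_{2^r})$, and let $P$ be its quadric. The Grassmannians of linear subspaces of $P$ are geometrically connected and geometrically cellular. Their geometric mod $2$ Chow groups contain Vishik's \emph{elementary classes}, which have codimension at most $\dim P=2^r-1$. We use the following result from \cite[\S5]{Vu}. There is a set $\Sigma$ of elementary classes, containing the class of a point of $P$, such that:
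\begin{itemize}
\item[(a)] No class in $\Sigma$ is rational over $k$.
\item[(b)] If no class in $\Sigma$ is rational over an extension $E/k$, the same is true over $E(\psi)$ for every nondegenerate quadratic form $\psi$ over $E$ of dimension greater than $2^r+1$.
\end{itemize}

\begin{theorem}\label{uinv}
For every $r\geq3$ there is a field of characteristic zero which is $C_{r+1}$ and has $u$-invariant $2^r+1$.
\end{theorem}
\begin{proof}
Call an extension of $k$ good if no class in $\Sigma$ is rational over it. The field $k$ is good by (a). Goodness passes to unions of chains, and by transfer to extensions of odd degree. The classes in $\Sigma$ have codimension less than $2^r$. So by Corollary \ref{cellular}, goodness also passes to $(r+1)$-neutral extensions.

Put $k_0=k$. Given a good field $k_i$, first adjoin successively the function fields of all nondegenerate forms over $k_i$ of dimension greater than $2^r+1$. Next pass to the fixed field of a Sylow $2$-subgroup. Finally apply Lemma \ref{tower} with $n=r+1$. The resulting field $k_{i+1}$ is good, by (b) and the preceding paragraph.

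The union $K$ of the $k_i$ is good, so $\phi$ is anisotropic over $K$. Every quadratic form over $K$ of larger dimension is isotropic by construction. Hence $u(K)=2^r+1$. A form of degree $d$ in more than $d^{r+1}$ variables over $k_i$ has a nontrivial zero over $k_{i+1}$ by Lemma \ref{forms}. Hence $K$ is $C_{r+1}$.
\end{proof}

\end{document}
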